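\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\ddb}{\partial\bar\partial}
\newcommand{\ctr}{\mathbin{\lrcorner}}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Positivity and the Kodaira problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

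\begin{abstract}
Ni and Zheng proved that a compact K\"ahler manifold with positive 2nd scalar curvature is projective. We determine what remains of this for the $k$-th scalar curvature $S_k$, assuming only that its pointwise minimum has positive integral. For $k=2$ the manifold is still projective. For $k=3$ it has arbitrarily small projective deformations. For $k\ge4$ nothing of the kind holds: in every dimension $m\ge5$ there is a compact K\"ahler manifold with $S_4>0$ which cannot be deformed to a projective one. The case $k=3$ rests on a positive solution of the Kodaira problem, in all dimensions, for rationally connected fibrations over surfaces. We also show that the metric has to be K\"ahler, which disproves a conjecture of X. Yang on quasi-positive Hermitian metrics.
\end{abstract}
\maketitle

\section{Introduction}

Let $(M^m,g)$ be a compact connected K\"ahler manifold of complex dimension $m$, with K\"ahler form $\omega$, curvature tensor $R$ and holomorphic sectional curvature $H$. We keep the conventions of \cite{NZ}. The $k$-scalar curvature of a $k$-dimensional subspace $\Sigma$ of the holomorphic tangent space $T'_xM$, with unitary basis $\{E_i\}$, is
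$$
S_k(x,\Sigma)=\sum_{i,j=1}^kR(E_i,\overline E_i,E_j,\overline E_j).
$$
By Berger's lemma it is $k(k+1)/2$ times the mean of $H$ over the unit sphere of $\Sigma$. Put $\kappa_k(x)=\min_\Sigma S_k(x,\Sigma)$. Averaging over the $k$-planes inside a $p$-plane gives
\begin{equation}\label{eq:mono}
\kappa_p\ge\frac{p(p+1)}{k(k+1)}\,\kappa_k\qquad(k\le p\le m).
\end{equation}

Ni and Zheng \cite{NZ} extended X. Yang's theorem \cite{Y18} on manifolds with $H>0$ as follows.

\medskip
{\it If $\kappa_2>0$ everywhere, then $h^{2,0}(M)=0$ and $M$ is projective.}
\medskip

Later Ni \cite{Ni} obtained this conclusion from another pointwise condition, BC-2 positivity. Tang \cite{Tang} obtained it when $\kappa_2$ is quasi-positive, that is, nonnegative and somewhere positive. S. Zhang and X. Zhang \cite{ZZ} proved a structure theorem for $\kappa_k\ge0$.

As observed in \cite{NZ}, the product of a non-algebraic two-dimensional torus with $\PP^1$ has $S_3>0$, so projectivity stops at $k=2$. This product can, however, be deformed to a projective manifold. One is led to ask for which $k$ the positivity of $S_k$ forces a positive answer to the Kodaira problem. We say that $M$ has an {\em algebraic approximation} if it is the central fiber of a holomorphic family $\{M_t\}$ in which $M_t$ is projective for a sequence $t\to0$. Our main result removes the pointwise sign condition and finds the exact range of $k$.

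\begin{theorem}\label{thm:main} Let $(M^m,g)$ be a compact K\"ahler manifold.
\begin{enumerate}
\item If $\int_M\kappa_2\,dV>0$, then $h^{2,0}(M)=0$ and $M$ is projective.
\item If $\int_M\kappa_3\,dV>0$, then $M$ has an algebraic approximation.
\end{enumerate}
On the other hand:
\begin{enumerate}
\item[(3)] For every $m\ge5$ there is a compact K\"ahler manifold $M^m$, with $S_k>0$ everywhere for all $4\le k\le m$, which is not deformation equivalent to any projective manifold.
\end{enumerate}
\end{theorem}

Recall that $M$ has a {\em maximal rationally connected (MRC) fibration} $f:M\dashrightarrow Y$ \cite{Ca04}. This is a meromorphic map onto a compact K\"ahler manifold, holomorphic and proper over a dense Zariski open set, whose general fibers are rationally connected. The base $Y$ is not uniruled \cite{GHS}, and all holomorphic forms on $M$ are pulled back from $Y$. The {\em rational dimension} is $rd(M)=m-\dim Y$. Part (2) of Theorem \ref{thm:main} follows from the next two results.

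\begin{theorem}\label{thm:rd} If $\int_M\kappa_k\,dV>0$, then $rd(M)\ge m-k+1$. Hence $h^{p,0}(M)=0$ for $p\ge k$.
\end{theorem}

\begin{theorem}\label{thm:approx} Every compact K\"ahler manifold $M^m$ with $rd(M)\ge m-2$ has an algebraic approximation.
\end{theorem}

For quasi-positive $\kappa_k$, Theorem \ref{thm:rd} is due to Heier and Wong \cite{HW} when $M$ is projective, and follows from \cite{ZZ} in general. Our proof is the computation of Heier and Wong, together with the observation that it uses only the integral of $\kappa_k$. It also uses Ou's theorem \cite{Ou} that a non-uniruled compact K\"ahler manifold has pseudoeffective canonical bundle; this is the only place where \cite{Ou} enters. The case $k=1$ answers Problem 5.10(1) of Fan, Wang, Yang and Yau \cite{FWYY}. For the analogous integral condition on the Ricci curvature, see \cite{Bei, FWYY}.

The main work is in Theorem \ref{thm:approx}. For surfaces it is Kodaira's theorem. In dimension three, after partial results of Schrack \cite{Sch}, Lin \cite{Lin3} proved that all compact K\"ahler threefolds have algebraic approximations. He also treated manifolds of algebraic dimension $m-1$ \cite{Lin1}. Theorem \ref{thm:approx} restricts neither the dimension nor the algebraic dimension. It covers, for instance, the projectivization of any vector bundle on a compact K\"ahler surface, a test case proposed by Demailly, Eckl and Peternell \cite{DEP}.

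The bound $m-2$ is optimal, because the manifolds in part (3) have $rd(M)=m-3$. Voisin's counterexamples to the Kodaira problem \cite{V04,V06} have MRC bases of dimension at least four. Ours is a $\PP^1\times\PP^1$-bundle over a threefold. The idea of rigidifying a three-dimensional torus by $\PP^1$-bundles is from \cite{DEP}, where it was shown that three line bundles never suffice to give a counterexample. We combine two line bundles with an automorphism of order three, and detect the obstruction in the cohomology ring, as Voisin does.

One may also ask whether the metric in Theorem \ref{thm:main} can be merely Hermitian, with $S_k$ defined by averaging the Chern holomorphic sectional curvature. Yang conjectured that a compact K\"ahler manifold carrying a Hermitian metric with quasi-positive $H$ is projective and rationally connected (\cite[Conjecture 1.9]{Y20}; see also \cite{ZZ}). Both conclusions fail.

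\begin{proposition}\label{prop:herm} There is a non-projective compact K\"ahler fivefold with a Hermitian metric such that $H\ge0$ everywhere and $H>0$ on a dense open set.
\end{proposition}

Two questions are not settled here. Theorem \ref{thm:main} leaves out the single pair $(k,m)=(4,4)$, which belongs to Lin's question on uniruled fourfolds \cite[Question 7.2]{Lin3}. Proposition \ref{prop:herm} does not decide Yang's conjecture when $H>0$ everywhere.

\section{The projectivity of $M$ with positive total $\kappa_2$}

Let $s$ be a local holomorphic $p$-form which is decomposable at every point, and put $\psi=|s|^2$. Where $s\ne0$, choose a unitary frame such that $E_{p+1},\dots,E_m$ span the kernel of $s$. The Bochner formula \cite[Lemma 2.1]{NZ} reads
$$
\partial_v\bar\partial_{\bar v}\psi=|\nabla_vs|^2+\psi\sum_{i=1}^pR(v,\bar v,E_i,\overline E_i).
$$
Since $|\partial_v\psi|^2\le\psi|\nabla_vs|^2$, for $\epsilon\ge0$ we get
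\begin{equation}\label{eq:bochner}
\partial_v\bar\partial_{\bar v}\log(\psi+\epsilon)\ge\frac{\psi}{\psi+\epsilon}\sum_{i=1}^pR(v,\bar v,E_i,\overline E_i).
\end{equation}
Write $\Delta'u=\sum_{i\le p}u_{i\bar i}$ and $\Delta''u=\sum_{i>p}u_{i\bar i}$, so that $\Delta=\Delta'+\Delta''$.

\begin{proof}[Proof of Theorem \ref{thm:main}(1)] Suppose that $M$ has a nonzero holomorphic $2$-form. As in \cite{NZ}, let $s$ be its last nonzero exterior power. This is a closed decomposable form of degree $p\ge2$. Put $u=\log(\psi+\epsilon)$ with $\epsilon>0$. If $p<m$, the form $\Omega=\ii^{\,p^2}s\wedge\bar s\wedge\omega^{m-p-1}/(m-p-1)!$ is closed and positive, so by Stokes' theorem
$$
\int_M\frac{\psi}{\psi+\epsilon}\Delta''u\,dV=\int_Me^{-u}\ii\ddb u\wedge\Omega=\int_Me^{-u}\ii\,\partial u\wedge\bar\partial u\wedge\Omega\ge0 .
$$
If $p=m$, the left side is zero. Subtract this from $\int_M\Delta u\,dV=0$ and use (\ref{eq:bochner}). With $C$ depending only on $g$,
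$$
0\ge\int_M\Big(\Delta'u+\frac{\epsilon}{\psi+\epsilon}\Delta''u\Big)dV\ge\int_M\frac{\psi}{\psi+\epsilon}\Big(\kappa_p-\frac{C\epsilon}{\psi+\epsilon}\Big)dV .
$$
Letting $\epsilon\to0$ gives $\int_M\kappa_p\,dV\le0$, contrary to (\ref{eq:mono}). So $h^{2,0}=0$, and $M$ is projective by Kodaira's criterion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rd}] Suppose that the base $Y$ of the MRC fibration has dimension $p\ge k$. Choose a modification $\pi:\hat M\to M$ such that $\hat f=f\circ\pi$ is holomorphic. The line bundle $\cL=(\pi_*\hat f^*K_Y)^{**}$ injects into $\Omega^p_M$. By \cite{Ou},
$$
c_1(\cL)\cdot[\omega]^{m-1}=\hat f^*c_1(K_Y)\cdot\pi^*[\omega]^{m-1}\ge0 .
$$
Let $s$ be the image of a local generator of $\cL$, and put $u=\log|s|^2$. The currents $\ii\ddb u$ glue to a closed current in the class $-2\pi c_1(\cL)$, which is bounded below by $-C\omega$ because of (\ref{eq:bochner}). Let $U\subset M$ be a dense Zariski open set on which $f$ is a proper submersion onto its image. The current is smooth and integrable on $U$, and its mass on the null set $M\setminus U$ is nonnegative. Hence $\int_U\Delta u\,dV\le0$.

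On $U$ we may take $s=f^*\tau$, with $\tau$ a local generator of $K_Y$. Then $\Delta''$ is the Laplacian of the fibers $F$, and
$$
dV=e^{-u}\,\ii^{\,p^2}s\wedge\bar s\wedge\frac{\omega^{m-p}}{(m-p)!}.
$$
Since $\int_Fe^{-u}\Delta''u\,dV_F=\int_Fe^{-u}|\partial(u|_F)|^2dV_F\ge0$, Fubini's theorem gives $\int_U\Delta''u\,dV\ge0$. Therefore
$$
\int_M\kappa_p\,dV\le\int_U\Delta'u\,dV\le0,
$$
again contrary to (\ref{eq:mono}).
\end{proof}

\section{Fibrations over a non-algebraic surface}

In this section and the next, $M$ is a non-projective compact K\"ahler manifold with $rd(M)\ge m-2$. By Kodaira's criterion the MRC base $Y$ is a surface, and we take it to be minimal. We choose $\pi:\hat M\to M$ to be a composition of blow-ups with smooth centers lying over the indeterminacy locus of $f$.

Claudon and H\"oring \cite[Theorem 1.1]{CH} proved that a fibration between compact K\"ahler manifolds is a projective morphism if it induces an isomorphism on holomorphic $2$-forms. So there are a line bundle $\hat L$ on $\hat M$ and a K\"ahler form $\omega_Y$ such that
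\begin{equation}\label{eq:rel}
c_1(\hat L)+\hat f^*[\omega_Y]\quad\text{is a K\"ahler class.}
\end{equation}
Put $L=(\pi_*\hat L)^{**}$. If $Y$ were projective, $M$ would be Moishezon and K\"ahler, hence projective. Thus $Y$ is not algebraic, and the classification of surfaces \cite{BHPV} leaves two cases.

\smallskip
(I) There is an elliptic fibration $p:Y\to B$ over a curve. All meromorphic functions on $Y$ come from $B$, and all curves lie in fibers.

(II) $Y$ is a torus or a K3 surface with no nonconstant meromorphic function. Then $\NS(Y)$ is negative definite. Contracting the finitely many curves of $Y$ gives $q:Y\to Y_0$, where $Y_0$ has only rational double points and contains no curve. The dualizing sheaf of $Y_0$ is generated by the symplectic form $\sigma$.
\smallskip

The fibers of $\pi$ are rationally chain connected, so $\hat f$ maps each of them to a point or to a connected union of rational curves. Hence $p\circ f$ is holomorphic in case (I), and $q\circ f$ is holomorphic in case (II). Away from the finitely many rational curves of $Y$, the map $f$ itself is holomorphic and proper, $\pi$ is an isomorphism, and $L=\hat L$.

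Projective deformations will come from Green's density criterion; see \cite[Proposition 5.20]{Vbook} and \cite{Bu}.

\begin{lemma}\label{lem:green} Let $\{M_t\}$ be a holomorphic family over a ball, with $M_0=M$. Suppose that for some K\"ahler class $[\omega]$ the contractions $\xi\ctr[\omega]$, with $\xi\in H^1(M,T_M)$ running over the Kodaira--Spencer classes of the family at $0$, fill $H^2(M,\cO_M)$. Then $M_t$ is projective for a sequence $t\to0$.
\end{lemma}

The second tool is an infinitesimal form of a principle which goes back to Campana \cite{Ca81} and Fujiki \cite{Fu}: algebraic data cannot vary along the fibers of the algebraic reduction.

Let $X$ be a compact connected normal complex space, and let $E$ be a coherent sheaf on $X$ of generic rank $r$. A {\em tensor sheaf} is the reflexive hull $\cT$ of a finite direct sum of sheaves $E^{\otimes a}\otimes(E^*)^{\otimes b}$. It corresponds to a representation $V$ of $GL_r$. Let $\cF\subset\cT$ be a coherent subsheaf. On a dense Zariski open set, $X$ is smooth, $E$ is locally free and $\cF$ is a subbundle. Over this set, reading $\cF$ in a frame of $E$ gives an equivariant holomorphic map
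$$
\Phi_\cF:\Fr(E)\longrightarrow \operatorname{Gr}(V)
$$
from the frame bundle to a Grassmannian.

\begin{lemma}\label{lem:orbit} For $y$ in a dense open subset of $X$ the following holds. If $w\in T_yX$ annihilates every meromorphic function on $X$ which is holomorphic at $y$, then $w$ lifts to a tangent vector of $\Fr(E)$ in the kernel of $d\Phi_\cF$.
\end{lemma}

\begin{proof} The Zariski closure $W$ of the image of $\Phi_\cF$ is irreducible and $GL_r$-stable. By Rosenlicht's theorem \cite{Ro}, a dense stable open subset of $W$ has a geometric quotient. Shrinking it, we obtain a smooth dense stable open set $W'\subset W$, with invariant regular functions $\psi_i$, such that the tangent spaces of the orbits in $W'$ are the common kernels of the $d\psi_i$.

The functions $\psi_i\circ\Phi_\cF$ descend to a dense open subset of $X$, and they are meromorphic on all of $X$. Indeed, near any point we can choose $r$ generically independent sections of $E$, and in this meromorphic frame local generators of $\cF$ have meromorphic coordinates. So if $\tilde w$ is any lift of $w$, then $d\Phi_\cF(\tilde w)$ is tangent to an orbit. By equivariance we can cancel it by adding a vertical vector to $\tilde w$.
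\end{proof}

We apply this to polarized families. Let $h:Z\to X$ be proper, and let $\cL$ be a coherent sheaf on $Z$. Assume that, over a dense Zariski open set, $h$ is smooth and $\cL$ is a relatively ample line bundle. Replace $\cL$ by a high power, and put
\begin{equation}\label{eq:quadrics}
E=h_*\cL,\qquad \cI=\ker\big(\operatorname{Sym}^2E\to h_*\cL^{\otimes2}\big).
\end{equation}
Over a smaller Zariski open set, $Z$ is embedded in $\PP(E)$ and its ideal is generated by $\cI$. Thus $\Phi_\cI$ records the embedded fiber. In particular, {\em the first order deformation of the pair $(Z_y,\cL|_{Z_y})$ in a direction $w$ as in Lemma \ref{lem:orbit} is trivial.}

\section{The algebraic approximation of $M$}

We now prove Theorem \ref{thm:approx}, and with it Theorem \ref{thm:main}(2).

\subsection{Case (I)} Put $\varphi=p\circ f:M\to B$. For general $b\in B$ the fiber $M_b$ is smooth, and $f_b:M_b\to Y_b$ has rationally connected general fibers. So $H^1(M_b,\cO)=f_b^*H^1(Y_b,\cO)$ has dimension one.

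\begin{lemma}\label{lem:field} For $b$ in a dense open subset of $B$ there is a holomorphic vector field $v$ on $M_b$ with $v\ctr[\omega]\ne0$ in $H^1(M_b,\cO)$.
\end{lemma}

\begin{proof} Consider $Z=M\times_BY\to Y$, and let $J$ be the ideal sheaf of the graph of $f$ in $Z$. The sheaf $\cL=\mathrm{pr}_1^*L\otimes\mathcal Hom(J^n,\cO_Z)$ is coherent. For $y\in Y_b$ with $b$ general, the fiber of $Z$ over $y$ is $M_b$, and $\cL$ restricts to
$$
L_y=L\otimes f_b^*\cO_{Y_b}(ny).
$$
By (\ref{eq:rel}) this is ample if $n\ge\int_{Y_b}\omega_Y$.

Vectors tangent to $Y_b$ annihilate the meromorphic functions of $Y$. So, for general $y$, moving $y$ in $Y_b$ gives a trivial first order deformation of the pair $(M_b,L_y^{\otimes N})$, for a suitable $N$. This deformation keeps $M_b$ fixed and moves the line bundle in a nonzero direction $e\in H^1(M_b,\cO)$. By the Atiyah exact sequence, its triviality means that $e=v\ctr c_1(L_y)$ for some holomorphic vector field $v$.

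Let $\alpha$ be a nonzero holomorphic $1$-form on $M_b$, and let $\eta$ be any K\"ahler form there. The function $\alpha(v)$ is constant, and
$$
\alpha(v)\int_{M_b}\eta^{m-1}=(m-1)\int_{M_b}\alpha\wedge(v\ctr\eta)\wedge\eta^{m-2}.
$$
Since $\bar\alpha$ spans $H^1(M_b,\cO)$, we have $v\ctr[\eta]\ne0$ if and only if $\alpha(v)\ne0$. Apply this first to $[\eta]=c_1(L_y)$ and then to $\eta=\omega|_{M_b}$.
\end{proof}

Let $\mathcal V$ be the direct image under $\varphi$ of the sheaf of vertical vector fields. By Lemma \ref{lem:field} and generic base change, contraction with $[\omega]$ gives a map $\mathcal V\to R^1\varphi_*\cO_M$ whose cokernel has finite support. Since $B$ is a curve, the first arrow in
\begin{equation}\label{eq:leray}
H^1(B,\mathcal V)\longrightarrow H^1(B,R^1\varphi_*\cO_M)\longrightarrow H^2(M,\cO_M)
\end{equation}
is onto. The second arrow, from the Leray spectral sequence, is onto as well. Indeed, the corresponding arrow for $p:Y\to B$ is onto because $R^2p_*\cO_Y=0$, and $\hat f^*$ maps $H^2(Y,\cO)$ onto $H^2(\hat M,\cO)=H^2(M,\cO)$.

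We deform $M$ by regluing, as Kodaira did for elliptic surfaces. Cover $B$ by a disc $D$ and the complement $D'$ of a smaller closed disc. Both sets are Stein, so a basis of $H^1(B,\mathcal V)$ is represented by vertical vector fields $v_j$ over the annulus $D\cap D'$. These fields are complete, since the fibers are compact. Let $M_t$ be obtained by gluing $\varphi^{-1}(D)$ to $\varphi^{-1}(D')$ by the time one flow of $\sum t_jv_j$. The Kodaira--Spencer classes of this family are the Mayer--Vietoris coboundaries of the $v_j$. Up to sign, their contractions with $[\omega]$ are the images of the $v_j$ under (\ref{eq:leray}). So Lemma \ref{lem:green} applies.

\subsection{Case (II)} We now write $f$ for the holomorphic map $M\to Y_0$. It has connected fibers, and $f^*:H^2(Y_0,\cO)\to H^2(M,\cO)\cong\C$ is an isomorphism. Every proper analytic subset of $Y_0$ is finite. We denote by $Y^\circ$ the complement of a sufficiently large finite set, and regard it also as an open subset of $Y$. Let $\Theta$ be the sheaf of derivations of $\cO_{Y_0}$. The plan is to find a sheaf of infinitesimal symmetries of $M$ which is large enough to move the periods and small enough to be unobstructed.

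\smallskip
{\em Step 1. The sheaf $\cA$.} Replace $L$ by a power and define $E=f_*L$ and $\cI$ as in (\ref{eq:quadrics}). Let $\cB$ be the direct image of the sheaf of differential operators of order at most one on $L$. It is a torsion free coherent sheaf of Lie algebras. The symbol gives morphisms of Lie algebras $\cB\to f_*T_M$ and $\rho:\cB\to\Theta$. The sheaf $\cB$ acts on $E$, and so on every tensor sheaf, by the Leibniz rule.

For a saturated coherent subsheaf $\cF$ of a tensor sheaf $\cT$, the stabilizer
$$
\cB_\cF=\ker\big(\cB\to\mathcal Hom(\cF,\cT/\cF)\big)
$$
is a saturated coherent Lie subalgebra, and $\cB_{\cF\oplus\cF'}=\cB_\cF\cap\cB_{\cF'}$. Choose $\cF$ so that $\cA=\cB_\cF$ has the least possible rank. We may assume that the saturation of $\cI$ is a summand of $\cF$. By minimality,
\begin{equation}\label{eq:min}
\cA\text{ preserves every saturated coherent subsheaf of every tensor sheaf.}
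\end{equation}

Over $Y^\circ$, sections of $\cB$ are the infinitesimal automorphisms of the polarized family, that is, the infinitesimal automorphisms of $E$ which preserve $\cI$. So sections of $\cA$ are the invariant vector fields on $\Fr(E)$ which annihilate $\Phi_\cF$. As $Y_0$ has only constant meromorphic functions, Lemma \ref{lem:orbit} shows that $\rho:\cA\to\Theta$ is generically onto. We may therefore assume that it is onto over $Y^\circ$.

Following the flows of local sections of $\cA$, we see that $\Phi_\cF$ takes its values in a single orbit. Let $P$ be a connected component of a nonempty fiber of $\Phi_\cF$. Then $P\to Y^\circ$ is a principal bundle under an algebraic subgroup $G\subset GL_r$, and $\cA|_{Y^\circ}$ is the sheaf of $G$-invariant vector fields on $P$. Thus sections of $\cA^*$ define invariant holomorphic $1$-forms on $P$.

\smallskip
{\em Step 2. Invariant forms on $P$.}

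\begin{lemma}\label{lem:kernel} If $\gamma\in H^2(Y,\C)$ pulls back to zero on $P$, then $\gamma\in\NS(Y)\otimes\C$.
\end{lemma}

\begin{proof} Let $G^0$ be the identity component of $G$, and let $\nu:Y'=P/G^0\to Y^\circ$ be the associated finite covering. The kernel of $H^2(Y',\C)\to H^2(P,\C)$ is the transgression of $H^1(G^0,\C)$. It is therefore spanned by the Chern classes of the line bundles $N_\chi$ attached to the algebraic characters $\chi$ of $G^0$. Pushing forward by $\nu$, we find that $\gamma|_{Y^\circ}$ is a combination of the classes $c_1(\det\nu_*N_\chi)$. The line bundles $\det\nu_*N_\chi$ are attached to algebraic characters of $G$.

We claim that they extend to $Y$. Every algebraic representation of $G$ is a subquotient of a tensor representation of $GL_r$. Taking determinants, it is enough to extend a line subbundle of $\cT|_{Y^\circ}$, where $\cT$ is a tensor sheaf. Near a point of $Y_0\setminus Y^\circ$, the ratios of the coordinates of this line in a meromorphic frame extend meromorphically across the point, by Levi's theorem. So the line extends to a coherent subsheaf of $\cT$. The double dual of its pullback to $Y$ is the required line bundle.

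Finally, the kernel of $H^2(Y,\C)\to H^2(Y^\circ,\C)$ is spanned by classes of curves.
\end{proof}

\begin{lemma}\label{lem:closed} Let $\{U_i\}$ be an open cover of $Y_0$. Let $u_{ij}\in\cO(U_i\cap U_j)$ be a \v Cech cochain whose coboundary is locally constant, and let $\beta\in H^2(Y_0,\C)$ be the class of this coboundary. Assume that $q^*\beta$ has type $(1,1)$ and is orthogonal to $\NS(Y)$. If there are $\phi_i\in\cA^*(U_i)$ with
$$
\phi_j-\phi_i=du_{ij}\circ\rho ,
$$
then $q^*\beta=0$, and the $\phi_i$ are closed as $1$-forms on $P$.
\end{lemma}

\begin{proof} On $\mathfrak g=\ker(\rho|_\cA)\subset\mathcal End(E)$ the $\phi_i$ agree, and they define a morphism $\lambda:\mathfrak g\to\cO$. The graph of $\lambda$ is a coherent subsheaf of the tensor sheaf $\mathcal End(E)^{**}\oplus\cO$, and is a subbundle over $Y^\circ$. By (\ref{eq:min}) it is preserved there by $\cA$. This says that $\lambda([a,x])=\rho(a)\lambda(x)$ for $a\in\cA$ and $x\in\mathfrak g$, or equivalently that $d\phi_i(a,x)=0$.

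So the invariant forms $d\phi_i$ come from the base. They glue to a holomorphic $2$-form on $Y^\circ$, which equals $c\sigma$ for a constant $c$, by Hartogs' theorem. By the \v Cech--de Rham correspondence, the relations $d\phi_i=c\sigma$ and $\phi_j-\phi_i=du_{ij}$ show that $\gamma=q^*\beta\pm c[\sigma]$ pulls back to zero on $P$, for one choice of sign. By Lemma \ref{lem:kernel}, $\gamma\in\NS(Y)\otimes\C$. But $\gamma$ is also orthogonal to the nondegenerate lattice $\NS(Y)$, so $\gamma=0$. Comparing types gives $q^*\beta=0$ and $c=0$.
\end{proof}

\smallskip
{\em Step 3. A first order deformation.} We use Serre duality on $Y_0$ \cite{RR}. For coherent $\cG$, the Yoneda pairing
$$
\operatorname{Ext}^{2-i}(\cG,\cO)\times H^i(Y_0,\cG)\longrightarrow H^2(Y_0,\cO)\cong\C
$$
is perfect.

Since $\NS(Y)$ is negative definite and $H^{1,1}(Y,\R)$ is not, there is a nonzero $(1,1)$-class orthogonal to $\NS(Y)$. It is orthogonal to the exceptional curves, so it has the form $q^*\beta$. The image of $\beta$ in $H^2(Y_0,\cO)=H^2(Y,\cO)$ vanishes. Hence $\beta$ comes from $H^1(Y_0,\cO/\C)$, that is, from a cochain $(u_{ij})$ as in Lemma \ref{lem:closed}. By that lemma the class of $(du_{ij}\circ\rho)$ in $H^1(Y_0,\cA^*)\subset\operatorname{Ext}^1(\cA,\cO)$ is nonzero. By duality it pairs nontrivially with some $\xi\in H^1(Y_0,\cA)$.

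Let $\xi_M\in H^1(M,T_M)$ be the symbol of $\xi$. Its contraction with the class of $(df^*u_{ij})$ in $H^1(M,\Omega^1_M)$ is the pullback of this pairing, and so is nonzero. K\"ahler classes span $H^1(M,\Omega_M^1)$. Therefore, for a suitable K\"ahler class,
\begin{equation}\label{eq:first}
\xi_M\ctr[\omega]\ne0\quad\text{in }H^2(M,\cO)\cong\C .
\end{equation}

\smallskip
{\em Step 4. The obstructions vanish.} Put $A_n=\C[t]/(t^{n+1})$. For a sheaf $\cG$ of Lie algebras, let $\cG_n=\exp(\cG\otimes tA_n)$. The group $\cG_{n+1}$ is a central extension of $\cG_n$ by $\cG$. So a class in $H^1(\cG_n)$ lifts to $H^1(\cG_{n+1})$ if and only if an obstruction in $H^2(\cG)$ vanishes, and this obstruction is functorial in $\cG$.

Let $\phi^1,\dots,\phi^l$ be a basis of $\Hom(\cA,\cO)$. By Lemma \ref{lem:closed}, with $u_{ij}=0$, these forms are closed. Hence
$$
\Psi=(\rho,\phi^1,\dots,\phi^l):\cA\longrightarrow\cG:=\Theta\ltimes\cO^{\oplus l}
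$$
is a morphism of sheaves of Lie algebras. The map $\Hom(\cG,\cO)\to\Hom(\cA,\cO)$ is onto. So, by duality, $\Psi$ is injective on $H^2$, and it suffices to show that $\cG$ has no obstructions.

A class in $H^1(\cG_n)$ is given by a locally trivial deformation $Y_n$ of $Y_0$ over $A_n$ and $l$ classes in $H^1(Y_n,t\cO_{Y_n})$. We first lift $Y_n$ to $A_{n+1}$. If $Y$ is a torus, this is possible because tori are unobstructed. If $Y$ is a K3 surface, then $H^2(Y_0,\Theta)$ is dual to $\Hom(\Theta,\cO)$, which $\sigma$ identifies with $H^0(Y_0,\Theta)$. This space is zero, since vector fields lift to the minimal resolution $Y$. Next, the map $H^1(Y_0,\C)\to H^1(Y_0,\cO)$ is onto. By induction on the powers of $t$, so is
$$
H^1(Y_0,\C)\otimes tA_n\longrightarrow H^1(Y_n,t\cO_{Y_n}).
$$
Hence the $l$ classes lift too.

It follows that $\xi$ extends to a compatible sequence of classes in $H^1(\cA_n)$. Their symbols define a formal deformation of $M$ over $\C[[t]]$ with Kodaira--Spencer class $\xi_M$. It is induced by a formal arc in the Kuranishi space of $M$. By Artin's approximation theorem \cite{Ar} there is a convergent arc with the same tangent vector. By (\ref{eq:first}), Lemma \ref{lem:green} applies to the resulting family over a disc. This completes the proof of Theorem \ref{thm:approx}. \qed

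\section{The case $k\ge4$}

Here we prove Theorem \ref{thm:main}(3).

\subsection{The manifold} Let $\zeta=e^{2\pi\ii/3}$, and let $K=\Q(\zeta,\theta)$ with $\theta^3=2$. Put $\theta_j=\zeta^{j-1}\sqrt[3]2$, and let $z_1,z_2,z_3:K\to\C$ be the embeddings which fix $\zeta$ and send $\theta$ to $\theta_j$. They identify $K\otimes\R$ with $\C^3$. Give
$$
T=(K\otimes\R)/\Z[\zeta,\theta]
$$
the complex structure for which $\bar z_1,z_2,z_3$ are holomorphic.

Multiplication by $\zeta$ is an automorphism of $T$ with eigenvalues $\zeta^2,\zeta,\zeta$. So $T/\langle\zeta\rangle$ has isolated singular points of type $\frac13(2,1,1)$. At each of them, the weighted blow-up with these weights leaves one point of type $\frac12(1,1,1)$, which is resolved by one further blow-up. We obtain a compact K\"ahler threefold $Y$ with two exceptional divisors over each singular point $x$. Let $W_x$ be the span of their classes, and let $W=H^2(T,\Q)^\zeta$. The links of the singular points are rational homology spheres, so
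\begin{equation}\label{eq:sum}
H^2(Y,\Q)=W\oplus\bigoplus_xW_x .
\end{equation}
Products of classes in different summands vanish.

The forms $e_{jk}=dz_j\wedge d\bar z_k$ are a basis of $W\otimes\C$. We identify a Hermitian matrix $A$ with the real class $\ii\sum A_{jk}e_{jk}$. The cube of this class is a nonzero constant times $\det A$. The invariant holomorphic forms on $T$ are spanned by $1,e_{21},e_{31}$, so $\chi(\cO_Y)=3$.

For $n=0,1$ put
$$
\ell_n=\sqrt{-3}\,(\theta_1^ne_{11}+\theta_2^ne_{23}+\theta_3^ne_{32}).
$$
These classes have type $(1,1)$. They are also rational. Indeed, let $*$ be the involution of $K$ which fixes $\theta$ and conjugates $\zeta$. Then $\ell_n$ is the alternating form
$$
(a,b)\longmapsto\sqrt{-3}\,\tr_{K/\Q(\zeta)}\big(\theta^n(ab^*-ba^*)\big),
$$
which takes rational values on $K$. The matrices $A_n$ of the $\ell_n$ are invertible, and $A_1A_0^{-1}=\operatorname{diag}(\theta_1,\theta_2,\theta_3)$. Choose $N>0$ and line bundles $L_n$ on $Y$ with $c_1(L_n)=N\ell_n$, and set
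$$
M=\big(\PP(\cO\oplus L_0)\times_Y\PP(\cO\oplus L_1)\big)\times\PP^{m-5}.
$$
This is a bundle over $Y$ with fiber $F=\PP^1\times\PP^1\times\PP^{m-5}$.

\subsection{The metric} Fix Hermitian metrics on the $L_n$ and a K\"ahler form $\omega_Y$. Let $\eta$ be the sum of the curvature forms of the bundles $\cO(1)$ of the factors, and put $\omega_\epsilon=\epsilon^{-1}\omega_Y+\eta$. Around $y\in Y$, take normal coordinates and holomorphic frames which are unitary at $y$, and dilate the base coordinates by $\epsilon^{-1/2}$. As $\epsilon\to0$, the forms $\omega_\epsilon$ converge smoothly, and uniformly in $y$, to the product of the flat metric and the Fubini--Study metrics on $\C^3\times F$.

The limit has $H\ge0$, with $H>0$ on every vector which has a nonzero component along $F$. Every $4$-plane contains such a vector. By Berger's lemma and compactness, $S_4$ has a positive lower bound in the limit. Hence $\omega_\epsilon$ has $S_4>0$ for small $\epsilon$, and then $S_k>0$ for all $k\ge4$ by (\ref{eq:mono}).

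\subsection{The obstruction} Suppose that a projective manifold $M'$ is deformation equivalent to $M$. We identify the rational cohomology rings of $M$ and $M'$, and we note that $\chi(\cO_{M'})=\chi(\cO_M)=3$. Let $e^{\ii t}\in S^1$ act on $H^{p,q}(M')$ by $e^{\ii(p-q)t}$. This defines an action on $H^2(M,\R)$ which preserves the polynomial $x\mapsto x^m$. Let $D$ be its infinitesimal generator.

Let $\xi_n$ be the first Chern class of the relative tangent bundle of $\PP(\cO\oplus L_n)$, so that $\xi_n^2=N^2\ell_n^2$. Let $\xi_2$ be the hyperplane class of $\PP^{m-5}$, to be omitted when $m=5$. For $x=y+\sum a_i\xi_i$ with $y\in H^2(Y,\R)$, we have, up to a nonzero constant,
$$
x^m=a_0\,a_1\,a_2^{m-5}\,\big(y^3+N^2(a_0^2\ell_0^2+a_1^2\ell_1^2)\,y\big).
$$
The circle is connected and has no nontrivial real character. It therefore fixes each linear factor $a_i$, and hence also the cubic factor. So it preserves $H^2(Y,\R)$, and an element of it sends $\xi_i$ to $\xi_i+y_i$ with $y_i\in H^2(Y,\R)$. The terms of the cubic factor which are quadratic in $y$ give $y_i\,y^2=0$ for all $y$.

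By the hard Lefschetz theorem, the cubic form of $Y$ is nondegenerate, in the sense that a class $u$ with $u\,y^2=0$ for all $y$ is zero. Thus $y_i=0$. The circle therefore fixes the $\xi_i$, and on $H^2(Y,\R)$ it preserves the functions $y^3$, $\ell_0^2y$ and $\ell_1^2y$.

Let $u$ lie in one summand of (\ref{eq:sum}), and let $v,v'$ lie in another. Differentiating $uvv'=0$ gives $(Du)vv'=0$. By nondegeneracy, $D$ preserves every summand. A nontrivial circle action on a real plane contains $-1$, so it preserves no nonzero cubic form. Hence $D=0$ on each $W_x$.

By Frobenius' description of the linear maps which preserve the determinant, $D$ acts on $W\otimes\R$ by
$$
DA=XA+AX^*\qquad\text{for some }X\in\mathfrak{sl}_3(\C).
$$
The form $\ell_n^2y$ is a nonzero multiple of $\tr(A_n^{-1}A)$, and its invariance means that $XA_n+A_nX^*=0$. So $X$ commutes with $A_1A_0^{-1}$, which gives $X=\operatorname{diag}(x_1,x_2,x_3)$ and
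$$
De_{jk}=(x_j+\bar x_k)e_{jk}.
$$
The eigenvalues of $D$ are imaginary, so the $x_j$ are imaginary. From $DA_0=0$ we get $x_2=x_3$.

Suppose first that $x_1=x_2$. Then $D=0$, so $H^2(M')$ has type $(1,1)$. The even cohomology of $M$ is generated by $H^2$, by the hard Lefschetz theorem on $Y$. Thus $h^{2j,0}(M')=0$ for $j>0$, and $\chi(\cO_{M'})\le1$. This contradicts $\chi(\cO_{M'})=3$.

So $x_1\ne x_2$. On $M'$ the class $e_{21}$ then has type $(2,0)$ or $(0,2)$, while $e_{33}$ has type $(1,1)$. An ample class $\alpha$ on $M'$ gives a rational bilinear form $Q(u,v)=uv\,\alpha^{m-2}$. Since $\overline{e_{21}}=-e_{12}$, the Hodge--Riemann relations give
$$
Q(e_{21},e_{12})\ne0,\qquad Q(e_{33},e_{21})=0 .
$$
Let $\gamma$ be an automorphism of $\C$ which fixes $\zeta$ and sends $\theta_j$ to $\theta_{j+1}$, with indices modulo $3$. It acts on $H^1(T,\C)=\Hom_\Q(K,\C)$ by $dz_j\mapsto dz_{j+1}$ and $d\bar z_k\mapsto d\bar z_{k-1}$. Hence $\gamma e_{21}=e_{33}$ and $\gamma e_{12}=e_{21}$. As $Q$ is rational,
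$$
Q(e_{33},e_{21})=\gamma\big(Q(e_{21},e_{12})\big)\ne0 .
$$
This contradiction proves Theorem \ref{thm:main}(3). \qed

\section{The Hermitian case}

We finish with the proof of Proposition \ref{prop:herm}. The metric is Calabi's ansatz on $\PP^1$-bundles, with one coefficient changed from $1$ to $-3$.

Give $T=\R^4/\Z^4$ the Euclidean metric $h_0$ and an orthogonal complex structure compatible with the orientation. The constant anti-self-dual $2$-forms are then the trace free real $(1,1)$-forms, and they have an integral basis. Outside a countable set of complex structures, no nonzero rational self-dual form has type $(1,1)$. In that case $\NS(T)$ is negative definite and $T$ is not algebraic.

Fix such a structure, and choose Hermitian line bundles $L_1,L_2,L_3$ whose curvature forms are constant and span the trace free forms. The fiber product $M$ of the three bundles $\PP(\cO\oplus L_j)$ is a compact K\"ahler fivefold. It maps onto $T$, so it is neither projective nor rationally connected.

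Let $e^{t_j}$ be the squared norm on $L_j$. Around any point of $T$ there are linear coordinates $z$, centered at the point, and holomorphic fiber coordinates $w_j$ such that
$$
t_j=\log|w_j|^2+\theta_j(z,\bar z),
$$
where the $\theta_j$ are constant Hermitian forms spanning the trace free ones. Put $\mu(t)=e^t/(1+e^t)$ and $\rho=\mu'$, and define
$$
h=Ch_0+\sum_{j=1}^3\Big(\rho(t_j)\,|\partial t_j|^2-3\mu(t_j)\,\theta_j\Big).
$$
The $j$-th summand equals $\ddb\log(1+e^{t_j})-4\mu(t_j)\theta_j$. So $h$ is smooth on $M$, and it is positive definite for large $C$.

Where all $w_j\ne0,\infty$, use the coordinates $(z,\log w_j)$. Let $v=(u,\eta_1,\eta_2,\eta_3)$ be a constant vector, and put $c_j=\theta_j(u,\bar u)$. The Chern curvature satisfies
$$
R(v,\bar v,v,\bar v)=-\partial_v\bar\partial_{\bar v}\,h(v,\bar v)+\big|\partial_vh(v,\bar\cdot\,)\big|^2 .
$$
We have $\partial t_j(v)=\eta_j+\theta_j(u,\bar z)$ and $\partial_v\bar\partial_{\bar v}t_j=c_j$. At $z=0$, dropping the index $j$,
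\begin{align*}
\partial_v\bar\partial_{\bar v}\big(\rho\,|\partial t(v)|^2\big)&=\rho''|\eta|^4+3\rho'c\,|\eta|^2+\rho c^2,\\
\partial_v\bar\partial_{\bar v}\big(-3\mu c\big)&=-3\rho'c\,|\eta|^2-3\rho c^2 .
\end{align*}
At $z=0$ the metric $h$ is block diagonal, and the $j$-th fiber component of $\partial_vh(v,\bar\cdot\,)$ is $\rho'(t_j)\eta_j^2$. It contributes $\rho'(t_j)^2|\eta_j|^4/\rho(t_j)$ to the squared norm. Since $(\rho')^2/\rho-\rho''=2\rho^2$, we obtain
$$
R(v,\bar v,v,\bar v)\ge2\sum_{j=1}^3\Big(\rho(t_j)\,c_j^2+\rho(t_j)^2|\eta_j|^4\Big).
$$
If $u\ne0$, the $c_j$ cannot all vanish. So the right side is positive for every $v\ne0$. Thus $H>0$ away from the six divisors $w_j=0,\infty$, and $H\ge0$ everywhere by continuity. \qed

\end{document}
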